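\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{problem}{Open Problem}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\F{{\mathcal F}}
\def\D{{\mathcal D}}
\def\W{{\mathcal W}}
\def\K{{\mathcal K}}
\def\HH{{\mathcal H}}
\def\Id{\mathrm{I}}
\def\tr{\operatorname{tr}}
\def\op{\mathrm{op}}

\title[Optimal transport in polynomial time]{A forward-backward Langevin system and a polynomial-time algorithm for optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
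\subjclass[2020]{49Q22, 60H30, 65C05}
\keywords{optimal transport, Monge--Amp\`ere equation, log-concave measures, curse of dimensionality, multilevel Monte Carlo}

\begin{document}

\begin{abstract}
Langevin dynamics turn the gradient of a strongly convex potential into a sample from its Gibbs measure in time polynomial in the dimension. We prove the corresponding statement for optimal transport. For two strongly log-concave measures on $\R^d$ whose potentials have bounded and Lipschitz Hessians, we compute the Brenier map and its Jacobian at any given point, to accuracy $\delta$, in time polynomial in $d$ and $1/\delta$. Accuracy $\eta\sqrt d$ at typical points requires only $\eta^{-C}$ evaluations of derivatives of the potentials, whatever the dimension. The same bound holds for estimating the Wasserstein distance and for sampling from the optimal coupling, with or without entropic regularization. The algorithm simulates a forward-backward system in which the Hessian of the transport potential is, up to a drift, a martingale in the nonpositively curved space of positive definite matrices. This structure yields a dimension-free bound on third derivatives of the potential. That bound in turn allows the fine time scales of the system to be computed from coarse data.
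\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A log-concave measure can be sampled efficiently in high dimension, although no grid could ever store it. It is natural to ask whether the optimal coupling of two such measures is also within reach. The difficulty is that this coupling has no explicit density. It is determined by a nonlinear equation, which the usual methods solve on a grid or a point cloud of size exponential in the dimension. Conforti, Lacker and Pal \cite{CLP} proposed to treat the problem as one of sampling under constraints, and introduced a diffusion for this purpose. The aim of this paper is to show that the problem can be solved in polynomial time, even without regularization.

Let $\mu(dx)=e^{-U(x)}dx$ and $\nu(dy)=e^{-V(y)}dy$ be probability measures on $\R^d$, and let $\Pi(\mu,\nu)$ be the set of their couplings. For $\epsilon\ge0$, let $\pi_\epsilon$ be the minimizer in
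\begin{equation}\label{eq:EOT}
\inf_{\pi\in\Pi(\mu,\nu)}\bigg(\frac12\int|x-y|^2\,\pi(dx,dy)+\epsilon H(\pi\,|\,\mu\otimes\nu)\bigg),
\end{equation}
where $H$ is relative entropy. By Brenier's theorem \cite{Brenier}, $\pi_0$ is carried by the graph of a map $T=\nabla\Phi_\infty$, where $\Phi_\infty$ is a convex solution of the Monge--Amp\`ere equation
\begin{equation}\label{eq:MA}
\log\det\nabla^2\Phi_\infty-V(\nabla\Phi_\infty)+U=0.
\end{equation}
We write $|\cdot|$ for the Euclidean norm of a vector and for the \emph{Frobenius} norm of a matrix. Our hypotheses involve a single parameter $\kappa\ge1$.

\begin{assumption}\label{as}
Each $W\in\{U,V\}$ is twice differentiable and satisfies, for all $x,x'\in\R^d$,
\[
\kappa^{-1}\Id\preceq\nabla^2W(x)\preceq\kappa\Id,\qquad |\nabla^2W(x)-\nabla^2W(x')|\le\kappa|x-x'|,\qquad|\nabla W(0)|\le\kappa\sqrt d.
\]
\end{assumption}

The last condition only fixes the origin. Typical points of $\mu$ and $\nu$ have norm of order $\sqrt d$, so we measure errors in units of
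\[
\omega(x):=\sqrt d+|x|.
\]
We work with real-number arithmetic. A \emph{step} is one of the following: an evaluation of $\nabla U$, $\nabla V$, $\nabla^2U$ or $\nabla^2V$; the draw of a uniform number or a standard Gaussian vector; an elementary operation on scalars; a sum or product of vectors or $d\times d$ matrices; or the application of a scalar function to a symmetric matrix. Our main result is the following.

\begin{theorem}\label{th:main}
For every $\kappa\ge1$ there are a constant $C=C(\kappa)$ and a randomized algorithm with the following property. Let $d\ge1$, let $(U,V)$ satisfy Assumption \ref{as}, and let $x\in\R^d$ and $\eta\in(0,1/2]$. Then the algorithm stops after at most $\eta^{-C}$ steps and returns a vector $\widehat T$ and a matrix $\widehat A$ such that
\[
\E|\widehat T-T(x)|^2+\E|\widehat A-\nabla T(x)|^2\le\eta^2\omega(x)^2.
\]
\end{theorem}

The number of steps does not depend on $d$. Taking $\eta=\delta/\omega(x)$, we obtain the gradient and Hessian of the solution of \eqref{eq:MA} at $x$, to absolute accuracy $\delta$, in time polynomial in $d$, $|x|$ and $1/\delta$. Each Hessian evaluation can be replaced by $d+1$ gradient evaluations (Remark \ref{re:implementation}). The second result addresses the sampling problem of \cite{CLP}.

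\begin{theorem}\label{th:sampling}
Let $\kappa\ge1$ and $\epsilon\ge0$. There is $C=C(\kappa,\epsilon)$ such that, under Assumption \ref{as} and for $\eta\in(0,1/2]$, each of the following can be produced in at most $\eta^{-C}$ steps:
\begin{enumerate}
\item a random pair $(\widehat X,\widehat Y)$ with $\W_2(\mathrm{Law}(\widehat X,\widehat Y),\pi_\epsilon)\le\eta\sqrt d$;
\item a random number $\widehat W$ with $\E|\widehat W-\W_2(\mu,\nu)|\le\eta\sqrt d$.
\end{enumerate}
\end{theorem}

Here $\W_2$ is the quadratic Wasserstein distance. For $\epsilon>0$, part (1) has a separate and simpler proof, which uses only gradients and does not need the Hessians to be Lipschitz. Its exponent blows up as $\epsilon\to0$, so Theorem \ref{th:main} cannot be deduced from it.

\subsection{A forward-backward Langevin system}\label{se:system}

The projected Langevin dynamics of \cite{CLP} preserve the marginals by means of drift terms such as $\E[Y_t\,|\,X_t]$. Evaluating this term is a regression problem in $d$ variables. We use instead conditional expectations given the \emph{past of the noise}, which can be estimated in any dimension by resampling the future. The price is that the dynamics run both forward and backward in time. On an interval $[0,S]$, consider vectors $X_t,Y_t$ and positive definite matrices $A_t$, adapted to a Brownian motion $B$, such that
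\begin{equation}\label{eq:system}
\begin{split}
dX_t&=-\nabla V(Y_t)\,dt+\sqrt2\,A_t^{-1/2}\,dB_t,\\
dY_t&=-\nabla U(X_t)\,dt+\sqrt2\,A_t^{1/2}\,dB_t,\\
dA_t&=(Q_t+f_t)\,dt+\sum_{k=1}^d\Gamma^k_t\,dB^k_t,
\end{split}
\end{equation}
where the $\Gamma^k_t$ are symmetric matrices and
\begin{equation}\label{eq:Qf}
Q_t=\frac12\sum_{k=1}^d\Gamma^k_tA_t^{-1}\Gamma^k_t,\qquad f_t=A_t\nabla^2V(Y_t)A_t-\nabla^2U(X_t).
\end{equation}
The boundary conditions are $X_0=x$ and $(Y_S,A_S)=(X_S,\Id)$. When $U=V$, a solution is given by $A=\Id$ and $X=Y$ the usual Langevin diffusion. In general we construct a solution for which $(Y_0,A_0)$ converges to $(T(x),\nabla T(x))$ exponentially fast in $S$.

The third equation is a consequence of the first two, but it is the one that makes the algorithm efficient. Without it, $A$ would have to be recovered from small increments of $Y$. That would magnify sampling errors by a power of the inverse mesh size at each of the roughly $\log(1/\eta)$ stages of a fixed point iteration. With it, $A_t$ is itself a conditional expectation. Its approximations then have controlled quadratic variation, however they were produced.

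We exploit this by expanding $\int A^{-1/2}dB$ and $\int Q\,dt$ over dyadic time scales. The contribution of scale $h$ costs a power of $1/h$ to compute, but its sensitivity to errors is of order $\sqrt h$. It may therefore be computed from a cheaper approximation. Balancing these two effects gives the polynomial bound.

\subsection{A dimension-free bound on third derivatives}

The gain of $\sqrt h$ requires $\sum_k(\Gamma^k_t)^2$ to be bounded in operator norm, uniformly in $d$. Geometry supplies this bound. The term $Q_t$ is exactly the It\^o drift of a martingale for the affine-invariant metric on positive definite matrices, and this metric has nonpositive curvature. One consequence is a higher-order companion to Caffarelli's contraction theorem \cite{Caffarelli}.

\begin{theorem}\label{th:calabi}
Under Assumption \ref{as}, there is $C=C(\kappa)$ such that
\[
|\nabla T(x)-\nabla T(x')|\le C|x-x'|\qquad\text{for all }x,x'\in\R^d.
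\]
\end{theorem}

\subsection{Examples and limitations}

The Frobenius--Lipschitz condition is familiar from the analysis of Hamiltonian Monte Carlo \cite{ChenGatmiry}. After a translation, Assumption \ref{as} holds with $\kappa$ independent of $d$ in the following two cases.

First, let $U(x)=|x|^2/2+\sum_j\ell_j((Mx)_j)$, where $M$ has bounded operator norm and the convex functions $\ell_j$ have bounded second and third derivatives. Then $\nabla^2U=\Id+M^\top\mathrm{diag}(\ell_j'')M$ has the required properties. This covers logistic regression posteriors with a normalized design, and massive lattice fields with smooth convex interactions.

Second, let $\mu$ be the convolution of a standard Gaussian with \emph{any} $1$-strongly log-concave measure. Then $\nabla^2U(x)=\Id-\E[ZZ^\top]$, where $Z$ is a centered $2$-strongly log-concave vector whose law depends on $x$. The third derivative of $U$, tested against a vector $v$ and a symmetric matrix $N$, is $-\E[(v\cdot Z)Z^\top NZ]$. By the Poincar\'e inequality this is at most $|v||N|$ in absolute value.

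Our exponents are large, and we make no claim of practical efficiency. We leave two questions open.

\begin{problem}
Can the Brenier map be computed in time polynomial in $\kappa$ as well as in $d$ and $1/\eta$? Is the Lipschitz condition on the Hessians needed in Theorem \ref{th:main}?
\end{problem}

\begin{problem}
Can the exponent in Theorem \ref{th:sampling} be chosen independently of $\epsilon$?
\end{problem}

\subsection{Additional prior literature}

The convergence results of \cite{CLP} have been extended on the torus to arbitrary initial laws by Feng, Sauldubois and Zhang \cite{FSZ}, and the geometry of $\Pi(\mu,\nu)$ is studied further in \cite{ChaintronLacker}. These works do not bound the cost of simulating the dynamics. When the marginals are known only through samples, the minimax rate for estimating $T$ deteriorates with $d$ at every fixed level of smoothness \cite{HutterRigollet}. Beigi, Etesami, Mahmoody and Najafi \cite{BEMN} ask for transport maps of small or optimal cost that can be evaluated in time polynomial in the dimension. For a product source and a sequentially samplable target they attain the Knothe--Rosenblatt cost, which is in general not optimal. We know of no earlier algorithm that computes the Brenier map in time polynomial in both $d$ and $1/\delta$ under Assumption \ref{as}.

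The parabolic Monge--Amp\`ere equation behind \eqref{eq:system} is the scaling limit of Sinkhorn's algorithm \cite{Berman,DKPS}. The first two lines of \eqref{eq:system} are a form of the mirror Langevin diffusion; see \cite{Kolesnikov,DKPS,CKP}. Third derivative estimates for \eqref{eq:MA} go back to Calabi \cite{Calabi}. The closest relatives of Theorem \ref{th:calabi} are the dimension-free estimates of Kolesnikov \cite{Kolesnikov} and of Klartag and Kolesnikov \cite{KK}, the latter also using the affine-invariant metric. The martingale property of $A$ is an instance of the principle that minimal submanifolds have harmonic Gauss maps \cite{RuhVilms}, in the geometry of Kim, McCann and Warren \cite{KMW}. Martingales in manifolds with a prescribed terminal value were constructed in \cite{Kendall,Darling}. From the theory of forward-backward equations we borrow the monotonicity method \cite{PengWu} and the splitting into short intervals \cite{Delarue}.

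On the numerical side we rely on multilevel Monte Carlo \cite{Heinrich,Giles}, used recursively as in the multilevel Picard method \cite{EHJK}. That method was designed for semilinear equations, and its standard form can suffer from the curse of dimensionality for control problems \cite{HN}. Our dyadic expansions follow the proof of the sewing lemma \cite{Gubinelli,Le}.

\subsection{Organization of the paper and notation}

Section \ref{se:geometry} studies the system \eqref{eq:system} and proves Theorem \ref{th:calabi}. Section \ref{se:MC} gives rules for bounding the cost of nested Monte Carlo estimators. Section \ref{se:scheme} combines the two to prove Theorem \ref{th:main}, and Section \ref{se:sampling} proves Theorem \ref{th:sampling}.

Positive constants $C,c$ depend only on $\kappa$, except in Section \ref{se:entropic}, and may change from line to line. We write $(\F_t)$ for the filtration of $B$, and set $\E_t=\E[\,\cdot\,|\,\F_t]$ and $\|\xi\|=(\E|\xi|^2)^{1/2}$. Two matrix inequalities are used without comment. The first is $|MN|\le\|M\|_\op|N|$, together with its transpose. The second is
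\[
|\phi(M)-\phi(N)|\le\mathrm{Lip}(\phi)\,|M-N|
\]
for symmetric $M,N$ and $\phi:\R\to\R$, which follows by expanding both sides in eigenbases of $M$ and $N$.

A pair $(U,V)$ satisfying Assumption \ref{as} is called \emph{regular} if $U-|\cdot|^2/2$ and $V-|\cdot|^2/2$ are smooth, and constant outside a compact set. Appendix \ref{ap} shows that it suffices to prove Theorems \ref{th:main} and \ref{th:calabi} for regular pairs. We assume regularity in Sections \ref{se:geometry} and \ref{se:scheme}.

\section{The geometry of the Hessian process}\label{se:geometry}

In this section we obtain solutions of \eqref{eq:system} from the parabolic equation
\begin{equation}\label{eq:PMA}
\partial_t\Phi_t=\log\det\nabla^2\Phi_t-V(\nabla\Phi_t)+U.
\end{equation}
Caffarelli's theorem \cite{Caffarelli} states that $T$ is $\sqrt{\beta/\alpha}$-Lipschitz if $\nabla^2U\preceq\beta\Id$ and $\nabla^2V\succeq\alpha\Id$. Applied to $T$ and its inverse, it gives $\kappa^{-1}\Id\preceq\nabla^2\Phi_\infty\preceq\kappa\Id$. Since the densities are smooth and positive, $\Phi_\infty$ is smooth \cite{CEF}. It is thus a stationary solution of \eqref{eq:PMA}.

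\begin{proposition}\label{pr:flow}
Equation \eqref{eq:PMA} has a smooth solution on $[0,\infty)\times\R^d$ with $\Phi_0=|\cdot|^2/2$ such that, with $\Theta_t=(\nabla\Phi_t,\nabla^2\Phi_t)$, the following hold for all $t\in[0,\infty]$ and $x\in\R^d$:
\begin{enumerate}
\item $\kappa^{-1}\Id\preceq\nabla^2\Phi_t(x)\preceq\kappa\Id$;
\item $\Theta_t$ is $C$-Lipschitz, and $|\Theta_t(x)|\le C\omega(x)$;
\item $|\Theta_t(x)-\Theta_\infty(x)|\le Ce^{-ct}\omega(x)$.
\end{enumerate}
\end{proposition}

Theorem \ref{th:calabi} is the case $t=\infty$ of (2). Existence and (1) follow from standard parabolic theory and are proved in Appendix \ref{ap}. Here we prove (2) and (3).

\subsection{The diffusion attached to a solution}

\begin{lemma}\label{le:ito}
Let $\Phi$ be a smooth solution of \eqref{eq:PMA} on $[0,S]\times\R^d$ whose Hessian lies between two positive multiples of $\Id$. For each $x$ there is an adapted solution of \eqref{eq:system} with
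\[
X_0=x,\qquad Y_t=\nabla\Phi_{S-t}(X_t),\qquad A_t=\nabla^2\Phi_{S-t}(X_t).
\]
The drift of $A_t^{-1}$ is $A_t^{-1}(Q_t-f_t)A_t^{-1}$.
\end{lemma}

\begin{proof}
With these substitutions, the equation for $X$ has locally Lipschitz coefficients of linear growth, hence a strong solution. Write $A=\nabla^2\Phi$, and let $\mathcal L=\tr(A^{-1}\nabla^2)-\nabla V(\nabla\Phi)\cdot\nabla$ be the generator. Differentiating \eqref{eq:PMA} once and twice in space gives
\begin{align*}
(\mathcal L-\partial_t)\nabla\Phi&=-\nabla U,\\
(\mathcal L-\partial_t)A_{ij}&=\tr(A^{-1}\partial_iA\,A^{-1}\partial_jA)+\big(A\nabla^2V(\nabla\Phi)A-\nabla^2U\big)_{ij}.
\end{align*}
It\^o's formula gives the equation for $Y$, and shows that $\Gamma^k=\sqrt2\sum_l(A^{-1/2})_{lk}\partial_lA$. By the symmetry of third derivatives,
\[
\frac12\sum_k(\Gamma^kA^{-1}\Gamma^k)_{ij}=\sum_{l,l',p,p'}(A^{-1})_{ll'}(A^{-1})_{pp'}\,\partial_{ilp}\Phi\,\partial_{jl'p'}\Phi=\tr(A^{-1}\partial_iA\,A^{-1}\partial_jA).
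\]
This proves the equation for $A$. The drift of $A^{-1}$ is $-A^{-1}(Q+f)A^{-1}+2A^{-1}QA^{-1}$.
\end{proof}

\subsection{A two-point inequality}

We recall some facts from \cite[Section 6.1]{Bhatia}. The affine-invariant distance between positive definite matrices is $D(A,A')=|\log(A^{-1/2}A'A^{-1/2})|$. Its geodesics are the curves $t\mapsto A^{1/2}e^{tN}A^{1/2}$ with $N$ symmetric, which solve $\ddot A=\dot AA^{-1}\dot A$. The distance between two geodesics is a convex function of time. Finally, $c|A-A'|\le D(A,A')\le C|A-A'|$ when both spectra lie in $[\kappa^{-1},\kappa]$.

\begin{lemma}\label{le:twopoint}
There are $L\ge2$ and $\lambda>0$, depending only on $\kappa$, with the following property. Let $(X,Y,A)$ and $(X',Y',A')$ solve \eqref{eq:system} on $[0,S]$ with the same Brownian motion and deterministic initial values. Suppose the spectra of $A_t$ and $A'_t$ stay in $[\kappa^{-1},\kappa]$. Then
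\[
G_t:=D(A_t,A'_t)^2+|Y_t-Y'_t|^2-L\,(X_t-X'_t)\cdot(Y_t-Y'_t)
\]
satisfies $G_0\le e^{-\lambda S}\E G_S$.
\end{lemma}

\begin{proof}
Let $\rho=|X-X'|^2+|Y-Y'|^2+|A-A'|^2$. We bound the drift of each term in $G$.

Put $N=A^{1/2}-A'^{1/2}$, so that $A^{-1/2}-A'^{-1/2}=-A^{-1/2}NA'^{-1/2}$ and $|A-A'|\le2\sqrt\kappa|N|$. The drift of $(X-X')\cdot(Y-Y')$ is
\[
-(\nabla V(Y)-\nabla V(Y'))\cdot(Y-Y')-(\nabla U(X)-\nabla U(X'))\cdot(X-X')-2|A^{-1/4}NA'^{-1/4}|^2,
\]
which is at most $-c\rho$. The drift of $|Y-Y'|^2$ is at least $-C\rho$.

The function $F(A,A')=D(A,A')^2=\tr\log^2(A^{-1}A')$ is smooth, and convex along pairs of geodesics. Taking initial velocities $\Gamma^k$ and $\Gamma'^k$, we find that its Euclidean derivatives satisfy
\[
d^2F\big[(\Gamma^k,\Gamma'^k),(\Gamma^k,\Gamma'^k)\big]+dF\big[\Gamma^kA^{-1}\Gamma^k,\ \Gamma'^kA'^{-1}\Gamma'^k\big]\ge0.
\]
Sum over $k$ and divide by $2$. By \eqref{eq:Qf}, the drift of $F(A,A')$ is at least
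\[
dF[f,f']=2\tr\big(\log(A^{-1}A')\,(A'^{-1}f'-A^{-1}f)\big).
\]
Here $|\log(A^{-1}A')|\le\kappa D(A,A')\le C\sqrt\rho$. Moreover $A^{-1}f=\nabla^2V(Y)A-A^{-1}\nabla^2U(X)$, so Assumption \ref{as} gives $|A'^{-1}f'-A^{-1}f|\le C\sqrt\rho$. The drift of $F(A,A')$ is therefore at least $-C\rho$.

Choose $L$ so large that the drift of $G$ is at least $\rho$, and then $\lambda$ so small that $\lambda|G|\le\rho$. Then $e^{-\lambda t}G_t$ is a local submartingale. It is a true one because $\sup_{t\le S}\rho_t$ is integrable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:flow}(2,3)]
Apply Lemma \ref{le:twopoint} to the solutions attached to $(\Phi_t)_{t\le S}$ and started at $x$ and $x'$. At time $S$ we have $Y=X$, $Y'=X'$ and $A=A'=\Id$, so $G_S\le0$. Hence $G_0\le0$, and by (1),
\[
D(\nabla^2\Phi_S(x),\nabla^2\Phi_S(x'))^2\le L\kappa|x-x'|^2.
\]
Thus $\Theta_S$ is $C$-Lipschitz for finite $S$.

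Next let $(X',Y',A')$ be attached to the stationary solution $\Phi_\infty$, and start both solutions at $x$. The identity $\int x\cdot\nabla U\,d\mu=d$ and its analogue for $\nu$ show that both measures have second moment at most $Cd$. As $T$ is $\kappa$-Lipschitz, $|T(0)|\le C\sqrt d$. By It\^o's formula,
\[
\frac d{dt}\E[X'_t\cdot Y'_t]=2d-\E[Y'_t\cdot\nabla V(Y'_t)+X'_t\cdot\nabla U(X'_t)]\le Cd-c\,\E[X'_t\cdot Y'_t].
\]
So $\E[X'_t\cdot Y'_t]\le C\omega(x)^2$ for all $t$. Since $z\cdot T(z)\ge c|z|^2-Cd$, we get $\|X'_S\|+\|Y'_S\|\le C\omega(x)$. At time $S$ we have $Y-Y'=(X-X')+(X'-Y')$. Because $L\ge2$, Young's inequality gives $G_S\le C(d+|X'_S-Y'_S|^2)$. On the other hand, $G_0\ge c|\Theta_S(x)-\Theta_\infty(x)|^2$. This proves (3), and the remaining assertions of (2) follow from it.
\end{proof}

\begin{corollary}\label{co:increments}
Let $(X,Y,A)$ be attached to the solution of Proposition \ref{pr:flow}. There is $C_0=C_0(\kappa)$ such that, for $0\le s\le t\le S$ with $t-s\le1$, the matrices
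\[
\E_s[(A_t-A_s)^2],\qquad\E_s[(A_t-A_s)A_t^{-1}(A_t-A_s)],\qquad\E_s[A_t-A_s]
\]
have operator norm at most $C_0(t-s)$.
\end{corollary}

\begin{proof}
For a unit vector $v$, the symmetry of third derivatives and Proposition \ref{pr:flow} give
\[
\sum_k|\Gamma^kv|^2=2\,|(\partial_v\nabla^2\Phi)A^{-1/2}|^2\le C.
\]
Hence $\sum_k(\Gamma^k)^2$, $Q$ and $f$ all have operator norm at most $C$. Now apply the It\^o isometry to $(A_t-A_s)v$.
\end{proof}

\section{A calculus for nested Monte Carlo}\label{se:MC}

This section reduces the design of an algorithm to an approximation problem. A \emph{functional at time $t$} is a measurable function $\xi(x,B)$ that depends on $B$ only through its restriction to $[0,t]$. Its values are vectors, symmetric matrices, or tuples of these. A functional at time $0$ is simply a function of $x$.

An \emph{estimator} at time $t$ is a procedure that receives $x$, may read values of $B$ on $[0,t]$, and has its own independent randomness. Its \emph{cost} is the largest number of steps it can take. In this count, reading a value of a path, or creating a new Brownian continuation of a path, is also one step. The estimator that returns $0$ is free, and all others cost at least $1$.

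\begin{definition}
A functional $\xi$ at time $t$ has \emph{weight} $w\ge1$ if for every $\delta>0$ there is an estimator $\hat\xi_\delta$ at time $t$, of cost at most $(w/\delta)^3$, such that $\|\hat\xi_\delta-\xi\|\le\delta\omega(x)$ for all $x$.
\end{definition}

Letting $\delta\downarrow w$ shows that $\|\xi\|\le w\omega(x)$. The functionals $x$, $\Id$, and $B_t-B_s$ for $0\le t-s\le1$ have bounded weight. The exponent $3$ could be replaced by any number larger than $2$. What matters is that a conditional expectation multiplies the weight only by a constant.

\begin{lemma}\label{le:rules}
In the following statements, $C'$ depends only on $C$.
\begin{enumerate}[(a)]
\item Let $\psi$ be a $C$-Lipschitz map of at most $C$ arguments, computable in $C$ steps, with $|\psi(0)|\le C\sqrt d$. If each $\xi_j$ has weight $w$, then $\psi(\xi_1,\xi_2,\ldots)$ has weight $C'w$.
\item If $\xi_1,\ldots,\xi_n$ have weights $w_1,\ldots,w_n$, and $p_j>0$ satisfy $\sum p_j\le1$, then $\sum\xi_j$ has weight $2\sum w_j/p_j$.
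\item If $\xi$ is a matrix functional at time $s$ of weight $w$, and $0\le t-s\le1$, then $\xi(B_t-B_s)$ has weight $C'w$.
\item Let $a$ be a random label, independent of $B$, which can be drawn in $C$ steps. Let $\xi_a$ be functionals of weight $w$, with estimators given by one procedure taking $a$ as input, and let $s_a\le s$. Then the mean over $a$ of $\E_{s_a}\xi_a$ is a functional at time $s$ of weight $C'w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), estimate the arguments to accuracy $\delta/C^2$ and apply $\psi$. When $\delta/w$ exceeds a suitable constant, return $0$ instead. For (b), estimate $\xi_j$ to accuracy $p_j\delta$; adding up the nonzero estimators at most doubles the cost. For (c), the error $\hat\xi_\delta-\xi$ is independent of $B_t-B_s$, so $\|(\hat\xi_\delta-\xi)(B_t-B_s)\|=\sqrt{t-s}\,\|\hat\xi_\delta-\xi\|$.

For (d) we may assume $\delta<w$. Let $n$ be the least integer with $2^{-n}w\le\delta/6$. A sample of level $l\in\{1,\ldots,n\}$ is produced as follows. Draw $a$, and continue $B|_{[0,s_a]}$ by an independent Brownian motion. On this path, run the estimators of $\xi_a$ with accuracies $2^{-l}w$ and $2^{1-l}w$, and take their difference. For accuracy $w$ use the zero estimator. The new path is a Brownian motion independent of $a$, so the sample has norm at most $3\cdot2^{-l}w\omega(x)$.

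Average $6^{n-l}$ samples of level $l$, all conditionally independent given $B$, and sum over $l$. The conditional means telescope, so by Jensen's inequality the bias has norm at most $2^{-n}w\omega(x)$. The expected conditional variance is at most
\[
9w^2\omega(x)^2\sum_{l=1}^n4^{-l}6^{l-n}\le27\cdot4^{-n}w^2\omega(x)^2.
\]
The total error is thus at most $\delta\omega(x)$. The cost is at most a constant times $\sum_l6^{n-l}8^l\le4\cdot8^n$, and $2^n\le12w/\delta$.
\end{proof}

We also need to compose two computed objects. An approximation of a Lipschitz function need not have a good Lipschitz constant, so rule (a) does not apply. The next lemma gets around this at the price of a small error.

\begin{lemma}\label{le:compose}
Let $\Theta$ be a $C$-Lipschitz function on $\R^d$ with $|\Theta|\le C\omega$. Let $\widetilde\Theta$ be a function of weight $w$ with $|\widetilde\Theta-\Theta|\le\delta_0\omega$, where $0<\delta_0\le1$. Let $X$ be a vector functional at time $t$ of weight $w$, with $\|X\|\le C\omega(x)$. Then there is a functional $\zeta$ at time $t$, of weight $C'w$, such that $\|\zeta-\Theta(X)\|\le C'\delta_0\omega(x)$.
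\end{lemma}

\begin{proof}
For $\delta\in[\delta_0,1]$, let $\hat\zeta_\delta$ be the output of the estimator of $\widetilde\Theta$ with accuracy $\delta$, run with fresh randomness on the input $\widehat X_\delta$. Its cost is at most $2(w/\delta)^3$. Conditioning on $\widehat X_\delta$ gives
\[
\|\hat\zeta_\delta-\Theta(X)\|\le(\delta+\delta_0)\|\omega(\widehat X_\delta)\|+C\|\widehat X_\delta-X\|\le C'\delta\omega(x).
\]
Define $\zeta=\E[\hat\zeta_{\delta_0}\,|\,B]$, which satisfies the stated bound. To estimate $\zeta$ within a constant times $\delta\omega(x)$, use $0$ if $\delta>1$, and $\hat\zeta_\delta$ if $\delta_0\le\delta\le1$. If $\delta<\delta_0$, average $\lceil(\delta_0/\delta)^2\rceil$ conditionally independent copies of $\hat\zeta_{\delta_0}$. In every case the cost is at most a constant times $(w/\delta)^3$.
\end{proof}

\begin{remark}\label{re:implementation}
The estimators above are built from the numerical bounds alone. The sequence of operations they perform does not depend on the values returned for $U$ and $V$. No path is ever stored in full: a value is drawn when it is first read, from its Gaussian law given the values already read. For an estimator of cost $N$, this bookkeeping takes $O(N^2)$ steps.

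In rule (a) it suffices to evaluate $\psi$ within a constant times $\delta\sqrt d$. So matrix functions need only be computed approximately. Likewise, $\nabla^2W(x)$ may be replaced by the symmetric part of the matrix with columns $(\nabla W(x+\delta e_j)-\nabla W(x))/\delta$, which is within $\kappa\delta\sqrt d$ of it.
\end{remark}

\section{The multiscale scheme}\label{se:scheme}

This section proves Theorem \ref{th:main}. It rests on the following approximation result.

\begin{proposition}\label{pr:scheme}
There is $\tau=\tau(\kappa)\in(0,1]$ such that, for all integers $i\ge0$ and $k\ge1$, there is a function $\Theta^{i,k}$ on $\R^d$ of weight $C^{i+k}$ with
\[
|\Theta^{i,k}(x)-\Theta_{i\tau}(x)|\le C2^{-k/8}\omega(x)\qquad\text{for all }x.
\]
Its estimators are built by the rules of Section \ref{se:MC}, in a way that depends only on $(\kappa,i,k)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
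By Propositions \ref{pr:flow}(3) and \ref{pr:scheme}, we can choose $i,k\le C\log(1/\eta)$ such that $|\Theta^{i,k}-\Theta_\infty|\le\eta\omega/2$. The weight of $\Theta^{i,k}$ is then at most $\eta^{-C}$. Run its estimator with accuracy $\eta/2$.
\end{proof}

Let $\tau\le1$ be a number to be chosen later; the constants $C$ will not depend on it. Fix $i\ge1$ and $x$. Let $\xi=(X,Y,A)$ be the solution of Lemma \ref{le:ito} with $S=i\tau$, restricted to $[0,\tau]$. Writing $Z=(Y,A)$ and $\sigma=A^{-1/2}$, we have
\[
Z_0=\Theta_{i\tau}(x),\qquad Z_\tau=\Theta_{(i-1)\tau}(X_\tau).
\]
Let $\D_m$ be the partition of $[0,\tau]$ into intervals of length $h_m=\tau2^{-m}$, and let $\mathcal T_m$ be the set of their endpoints. For a dyadic interval $I$, we always write $s<u<t$ for its left endpoint, midpoint and right endpoint. Its halves are $I^-=[s,u]$ and $I^+=[u,t]$, and we set $\Delta_IG=G_t-G_s$. For an adapted process $G$ defined at dyadic times, let
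\[
[G]_m=\max_{r\in\mathcal T_m}\|G_r\|+\Big(\sum_{I\in\D_m}\|\Delta_IG\|^2\Big)^{1/2},\qquad\langle G\rangle_m=\sum_{I\in\D_m}\|\E_s\Delta_IG\|.
\]
In the Doob decomposition of $G$ along $\mathcal T_m$, the predictable part has norm at most $\langle G\rangle_m$. The martingale part has orthogonal increments. It follows that
\begin{equation}\label{eq:doob}
[G]_m\le C\big(\|G_\tau\|+\langle G\rangle_m\big).
\end{equation}
By Proposition \ref{pr:flow}(2), Gronwall's inequality and Corollary \ref{co:increments}, there is $C_1=C_1(\kappa)$ with
\begin{equation}\label{eq:size}
[\xi]_m+\langle A\rangle_m\le C_1\omega(x)\qquad\text{for all }m.
\end{equation}

\subsection{Dyadic expansions}

For a dyadic interval $I$, define the $\F_s$-measurable matrices
\begin{gather*}
\Lambda_I=\tfrac12\E_s\big[(\Delta_IA)A_t^{-1}(\Delta_IA)\big],\qquad K_I=\E_s\big[A_t^{-1}-A_s^{-1}\big],\\
\Xi_I=\tfrac12\E_s\big[A_uK_{I^+}A_u-A_sK_{I^+}A_s\big].
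\end{gather*}
Expanding the product in $\Lambda_I$ gives
\begin{equation}\label{eq:LambdaK}
2\Lambda_I=\E_s\Delta_IA+A_sK_IA_s.
\end{equation}
For $I\in\D_m$, let $\D_j(I)$ be the set of the $2^j$ intervals of $\D_{m+j}$ contained in $I$.

\begin{lemma}\label{le:expansion}
For each dyadic interval $I$ we have, with convergence in $L^2$,
\begin{align}
\int_I\sigma_r\,dB_r&=\sigma_s\Delta_IB+\sum_{j\ge0}\sum_{J\in\D_j(I)}(\Delta_{J^-}\sigma)\,\Delta_{J^+}B,\label{eq:expX}\\
\E_s\int_IQ_r\,dr&=\Lambda_I+\sum_{j\ge0}\sum_{J\in\D_j(I)}\E_s\Xi_J.\label{eq:expQ}
\end{align}
\end{lemma}

\begin{proof}
The partial sums in \eqref{eq:expX} are the left Riemann sums of the integral. For \eqref{eq:expQ}, note that $K_I=K_{I^-}+\E_sK_{I^+}$. Together with \eqref{eq:LambdaK}, this gives $\Xi_I=\Lambda_{I^-}+\E_s\Lambda_{I^+}-\Lambda_I$. The partial sums in \eqref{eq:expQ} therefore equal $\sum_{J\in\D_n(I)}\E_s\Lambda_J$. If $J$ has left endpoint $s'$, then \eqref{eq:LambdaK} and Lemma \ref{le:ito} give
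\[
2\Lambda_J=\E_{s'}\int_J\Big(Q_r+f_r+A_{s'}A_r^{-1}(Q_r-f_r)A_r^{-1}A_{s'}\Big)dr.
\]
The integrand is bounded, and it converges to $2Q_r$ as $n\to\infty$.
\end{proof}

\subsection{Stability of the expansions}

We will evaluate these expansions on approximations of $A$ whose errors are small in Frobenius norm relative to $\sqrt d$. Such errors need not be small in operator norm, so truncations are needed. Fix $\phi_1,\phi_2\in C_c^\infty(\R)$ with $\phi_1(r)=r$ and $\phi_2(r)=r^{-1/2}$ on $[\kappa^{-1},\kappa]$. Let $\chi_I$ be the projection of $\R$ onto $[-C_0|I|,C_0|I|]$, with $C_0$ as in Corollary \ref{co:increments}. Given an adapted, square-integrable process $\widetilde A$ of symmetric matrices at dyadic times, define $\tilde a=\phi_1(\widetilde A)$, $\tilde\sigma=\phi_2(\widetilde A)$, and
\begin{equation}\label{eq:tilde}
\begin{split}
\widetilde\Lambda_I&=\tfrac12\chi_I\big(\E_s[(\Delta_I\tilde a)\tilde\sigma_t^2(\Delta_I\tilde a)]\big),\\
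\widetilde K_I&=\tilde\sigma_s^2\big(2\widetilde\Lambda_I-\chi_I(\E_s\Delta_I\widetilde A)\big)\tilde\sigma_s^2,\\
\widetilde\Xi_I&=\tfrac12\E_s\big[\tilde a_u\widetilde K_{I^+}\tilde a_u-\tilde a_s\widetilde K_{I^+}\tilde a_s\big].
\end{split}
\end{equation}
When $\widetilde A=A$, these equal $\Lambda_I$, $K_I$ and $\Xi_I$, by Corollary \ref{co:increments} and \eqref{eq:LambdaK}. When $\widetilde A=0$, they vanish. The next lemma is the heart of the proof. It assumes no regularity of $\widetilde A$.

\begin{lemma}\label{le:stability}
Let $G=\widetilde A-A$. For every $m\ge0$,
\begin{align}
\sum_{I\in\D_m}\|\Delta_I(\tilde\sigma-\sigma)\|^2&\le C[G]_m^2,\label{eq:stab1}\\
\sum_{I\in\D_m}\|\widetilde\Lambda_I-\Lambda_I\|&\le C\sqrt\tau\,[G]_m,\label{eq:stab2}\\
\sum_{I\in\D_m}\|\widetilde\Xi_I-\Xi_I\|&\le C\sqrt{h_m}\,\big([G]_{m+1}+\langle G\rangle_{m+1}\big).\label{eq:stab3}
\end{align}
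\end{lemma}

\begin{proof}
Let $I\in\D_m$ and $h=h_m$. Set $\gamma_I=\|\Delta_IG\|+\sqrt h\|G_s\|$, so that $\sum_{I\in\D_m}\gamma_I^2\le2[G]_m^2$. Since $\E_s[(\Delta_IA)^2]\preceq C_0h\Id$, every $\F_s$-measurable complex matrix $N$ satisfies
\begin{equation}\label{eq:cs1}
\|(\Delta_IA)N\|+\|N\Delta_IA\|\le C\sqrt h\|N\|.
\end{equation}
By duality, \emph{every} square-integrable random matrix $N$ satisfies
\begin{equation}\label{eq:cs2}
\|\E_s[(\Delta_IA)N]\|+\|\E_s[N\Delta_IA]\|\le C\sqrt h\|N\|.
\end{equation}

\smallskip\noindent\textbf{Step 1.} We claim that for $\phi\in\{\phi_1,\phi_2\}$,
\begin{equation}\label{eq:seconddiff}
\|\Delta_I(\phi(\widetilde A)-\phi(A))\|\le C\gamma_I.
\end{equation}
This implies \eqref{eq:stab1}. Write $M=A_s$, $N=G_s$ and $H=\Delta_IA$. Replacing $\widetilde A_t$ by $M+N+H$ costs at most $C\|\Delta_IG\|$. It remains to show that
\[
\|\phi(M+N+H)-\phi(M+H)-\phi(M+N)+\phi(M)\|\le C\sqrt h\|N\|.
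\]
By Fourier inversion, it suffices to prove this for $\phi(r)=e^{\mathrm i\theta r}$, with an extra factor $\theta^2$ on the right. We use Duhamel's formula
\[
e^{\mathrm i\theta P}-e^{\mathrm i\theta P'}=\mathrm i\theta\int_0^1e^{\mathrm ir\theta P}(P-P')e^{\mathrm i(1-r)\theta P'}dr,
\]
which also holds with $P$ and $P'$ exchanged in the two exponentials on the right. It expresses the second difference as $\mathrm i\theta$ times the integral over $r\in[0,1]$ of
\[
\big(e^{\mathrm ir\theta(M+N+H)}-e^{\mathrm ir\theta(M+N)}\big)Ne^{\mathrm i(1-r)\theta(M+H)}+e^{\mathrm ir\theta(M+N)}N\big(e^{\mathrm i(1-r)\theta(M+H)}-e^{\mathrm i(1-r)\theta M}\big).
\]
Apply the formula again to each bracket, placing the exponential without $H$ next to $N$. We obtain an integral, of total mass at most $\theta^2$, of products $O_1HO_2NO_3$ and $O_1NO_2HO_3$. In these products the $O_j$ are unitary and $O_2$ is $\F_s$-measurable. By \eqref{eq:cs1}, each has norm at most $C\sqrt h\|N\|$. This proves \eqref{eq:seconddiff}.

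\smallskip\noindent\textbf{Step 2.} Let $P=\sigma_t\Delta_IA$ and $\widetilde P=\tilde\sigma_t\Delta_I\tilde a$. Then
\[
\widetilde P-P=\tilde\sigma_t\,\Delta_I(\tilde a-A)+\Delta_I(\tilde\sigma-\sigma)\,\Delta_IA+(\tilde\sigma_s-\sigma_s)\,\Delta_IA.
\]
Since $\tilde\sigma_t$ and $\Delta_IA$ are bounded in operator norm, \eqref{eq:cs1} and \eqref{eq:seconddiff} give $\|\widetilde P-P\|\le C\gamma_I$.

We now use the dilation argument behind the inequality of Araki and Yamagami \cite{AY}. Conditionally on $\F_s$, regard $P$ as the operator $v\mapsto Pv$ from $\R^d$ to the space of square-integrable random vectors. Its squared Hilbert--Schmidt norm is $\E_s|P|^2$, and $P^*P=\E_s[P^\top P]$. The function $r\mapsto\chi_I(r^2)$ is $2\sqrt{C_0h}$-Lipschitz. Apply it to the finite-rank self-adjoint operators
\[
\begin{pmatrix}0&P^*\\P&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&\widetilde P^*\\\widetilde P&0\end{pmatrix}.
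\]
The upper left blocks of the results are $2\Lambda_I$ and $2\widetilde\Lambda_I$. Hence $|\widetilde\Lambda_I-\Lambda_I|^2\le Ch\,\E_s|\widetilde P-P|^2$, and
\begin{equation}\label{eq:Lambdaerr}
\|\widetilde\Lambda_I-\Lambda_I\|\le C\sqrt h\,\gamma_I.
\end{equation}
Since $2^mh=\tau$, the Cauchy--Schwarz inequality gives \eqref{eq:stab2}.

\smallskip\noindent\textbf{Step 3.} The middle factor in the definition of $\widetilde K_I$ has operator norm at most $Ch$. With \eqref{eq:Lambdaerr}, this gives $\|\widetilde K_I-K_I\|\le C(\sqrt h\gamma_I+\|\E_s\Delta_IG\|)$. Therefore
\begin{equation}\label{eq:Kerr}
\|\widetilde K_I\|_\op+\|K_I\|_\op\le Ch,\qquad\sum_{I\in\D_m}\|\widetilde K_I-K_I\|\le C\big([G]_m+\langle G\rangle_m\big).
\end{equation}
Now write
\[
2\widetilde\Xi_I=\E_s\big[(\Delta_{I^-}\tilde a)\widetilde K_{I^+}\tilde a_u\big]+\E_s\big[\tilde a_s\widetilde K_{I^+}(\Delta_{I^-}\tilde a)\big],
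\]
and likewise for $2\Xi_I$. The first terms differ by
\[
\E_s\big[\Delta_{I^-}(\tilde a-A)\,\widetilde K_{I^+}\tilde a_u\big]+\E_s\big[(\Delta_{I^-}A)(\widetilde K_{I^+}\tilde a_u-K_{I^+}A_u)\big].
\]
We bound these two expectations by \eqref{eq:seconddiff} and \eqref{eq:cs2} respectively. The second terms are treated in the same way. This gives
\[
\|\widetilde\Xi_I-\Xi_I\|\le Ch\gamma_{I^-}+C\sqrt h\,\|\widetilde K_{I^+}-K_{I^+}\|+Ch^{3/2}\big(\|G_s\|+\|G_u\|\big).
\]
Sum over $I\in\D_m$, using $2^mh\le1$ and \eqref{eq:Kerr} at generation $m+1$, to obtain \eqref{eq:stab3}.
\end{proof}

\subsection{Proof of Proposition \ref{pr:scheme}}

Set $\Theta^{0,k}(x)=(x,\Id)$, which equals $\Theta_0(x)$. For each $i\ge1$ we construct adapted processes $\xi^k=(X^k,Z^k)$ at dyadic times, with $Z^k=(Y^k,A^k)$, and set $\Theta^{i,k}=Z^k_0$. We take $\xi^k=0$ for $k\le0$. The construction involves an integer $k_0$ and constants $M,R$, chosen at the end. We prove the following two statements by induction on $i$ and, for fixed $i$, on $k$:
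\begin{align}
&e(k,m):=[\xi^k-\xi]_m+\langle A^k-A\rangle_m\le C_12^{(m-k)/8}\omega(x)&&\text{for }k\in\mathbb Z,\ m\ge0,\label{eq:indE}\\
&\xi^k_r\text{ has weight }M^mR^{k+(k_0+1)i}&&\text{for }k\ge1,\ r\in\mathcal T_m.\label{eq:indW}
\end{align}
For $k\le0$, \eqref{eq:indE} follows from \eqref{eq:size}. Let $k\ge1$, and abbreviate
\[
b_m=C_12^{(m-k)/8}\omega(x),\qquad w=R^{k+(k_0+1)i}.
\]
The constants $C$ below do not depend on $\tau,k_0,M$ or $R$.

\smallskip\noindent\textbf{Step 1. Approximate increments.} For $r\in[0,\tau)$, let $r_m$ be the largest point of $\mathcal T_m$ not exceeding $r$. Define the adapted process
\[
\bar\xi_r=(\bar X_r,\bar Y_r,\bar A_r):=\xi^{k-1}_0+\sum_{m\ge1}\big(\xi^{k-1-m}_{r_m}-\xi^{k-1-m}_{r_{m-1}}\big),
\]
and set $\bar f_r=\phi_1(\bar A_r)\nabla^2V(\bar Y_r)\phi_1(\bar A_r)-\nabla^2U(\bar X_r)$. By Assumption \ref{as}, $\bar f_r$ is a $C$-Lipschitz function of $\bar\xi_r$, and the same function maps $\xi_r$ to $f_r$.

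Let $\sigma^l=\phi_2(A^l)$, and let $\Lambda^l_I$ and $\Xi^l_I$ be given by \eqref{eq:tilde} with $\widetilde A=A^l$. For each dyadic interval $I$, define
\begin{align*}
\mathsf x_I&=-\int_I\nabla V(\bar Y_r)\,dr+\sqrt2\,\sigma^{k-1}_s\Delta_IB+\sqrt2\sum_{j\ge0}\sum_{J\in\D_j(I)}(\Delta_{J^-}\sigma^{k-1-j})\,\Delta_{J^+}B,\\
\mathsf y_I&=-\E_s\int_I\nabla U(\bar X_r)\,dr,\\
\mathsf a_I&=\E_s\int_I\bar f_r\,dr+\Lambda^{k-1}_I+\sum_{j\ge0}\sum_{J\in\D_j(I)}\E_s\Xi_J^{k-1-j},
\end{align*}
and let $\mathsf z_I=(\mathsf y_I,\mathsf a_I)$. All these sums are finite, because terms with a nonpositive superscript vanish. Note that finer scales use earlier approximations. By \eqref{eq:system} and Lemma \ref{le:expansion}, replacing every approximation by $\xi$ would turn $\mathsf x_I$ into $\Delta_IX$ and $\mathsf z_I$ into $\E_s\Delta_IZ$.

\smallskip\noindent\textbf{Step 2. Their errors.} We have $\xi_r=\xi_0+\sum_{m\ge1}(\xi_{r_m}-\xi_{r_{m-1}})$ in $L^2$. For $J\in\D_{m-1}$, the $m$th term equals $\Delta_{J^-}\xi$ when $r$ is in the interior of $J^+$, and vanishes in the interior of $J^-$. Hence, by the induction hypothesis,
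\[
\bigg(\frac1\tau\int_0^\tau\|\bar\xi_r-\xi_r\|^2dr\bigg)^{1/2}\le\sum_{m\ge0}2^{-m/2}e(k-1-m,m)\le Cb_0\sum_{m\ge0}2^{-m/4}\le Cb_0.
\]
Define
\[
\alpha_m=\Big(\sum_{I\in\D_m}\|\mathsf x_I-\Delta_IX\|^2\Big)^{1/2},\qquad\beta_m=\sum_{I\in\D_m}\|\mathsf z_I-\E_s\Delta_IZ\|.
\]
The time integrals contribute at most $C\tau b_0$ to $\alpha_m+\beta_m$. The terms $\sigma_s^{k-1}\Delta_IB$ and $\Lambda_I^{k-1}$ contribute at most $C\sqrt\tau\,e(k-1,m)$, by the It\^o isometry and \eqref{eq:stab2}. For fixed $j$, the errors of the summands in $\mathsf x_I$ are orthogonal. So by \eqref{eq:stab1} and \eqref{eq:stab3}, the $j$th terms of the two series contribute at most $C\sqrt{h_{m+j}}\,e(k-1-j,m+j+1)$. By the induction hypothesis, this is at most $C\sqrt\tau\,2^{-j/4}b_m$. Summing over $j$,
\begin{equation}\label{eq:alphabeta}
\alpha_m+\beta_m\le C\sqrt\tau\,b_m.
\end{equation}

\smallskip\noindent\textbf{Step 3. Their weights.} Assume $M\ge1$ and $R\ge16M$. By Lemma \ref{le:rules}(b) with $p_m=2^{-m-1}$, each $\bar\xi_r$ has weight
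\[
C\sum_{m\ge0}2^mM^mwR^{-1-m}\le Cw/R.
\]
By rules (a) and (d), with $r$ as the random label, the time integrals also have weight $Cw/R$.

Each expression in \eqref{eq:tilde} involves a bounded number of conditional expectations and products. Every factor in a product is a Lipschitz function bounded in operator norm, so each product is a $C$-Lipschitz map. Rules (a), (c) and (d) thus show, for $I\in\D_m$, that $\sigma_s^{k-1}\Delta_IB$ and $\Lambda_I^{k-1}$ have weight $CM^mw/R$. They also show that each summand with $J\in\D_j(I)$ has weight $CM^{m+j+1}wR^{-1-j}$. There are $2^j$ such summands. Use rule (b), giving each of them $p=2^{-2j-1}$. We conclude that
\begin{equation}\label{eq:incweight}
\mathsf x_I\text{ and }\mathsf z_I\text{ have weight }CM^{m+1}\frac wR\sum_{j\ge0}\Big(\frac{8M}R\Big)^j\le CM^{m+1}\frac wR.
\end{equation}

\smallskip\noindent\textbf{Step 4. The forward component.} Set $X^k_0=x$ and $X^k_\tau=x+\mathsf x_{[0,\tau]}$. For each dyadic interval $I$, proceeding from coarse to fine, set
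\[
X^k_u=X^k_s+\mathsf x_{I^-}.
\]
Let $G=X^k-X$. Then $\Delta_{I^-}G=\mathsf x_{I^-}-\Delta_{I^-}X$ and $\Delta_{I^+}G=\Delta_IG-\Delta_{I^-}G$. So $[G]_0\le2\alpha_0$ and $[G]_m\le[G]_{m-1}+3\alpha_m$. As $b_m$ grows geometrically, \eqref{eq:alphabeta} gives
\begin{equation}\label{eq:Xerr}
[X^k-X]_m\le C\sqrt\tau\,b_m.
\end{equation}
In particular $\|X^k_\tau\|\le C\omega(x)$. By \eqref{eq:incweight}, $X^k_\tau$ has weight $CMw/R$.

\smallskip\noindent\textbf{Step 5. The backward component.} By the induction on $i$, the function $\Theta^{i-1,k+k_0}$ has weight $w/R$; for $i=1$ this only requires $R\ge C$. It is within $\delta_0\omega$ of $\Theta_{(i-1)\tau}$, where $\delta_0=C_12^{-(k+k_0)/8}$. We take $k_0$ large enough that $\delta_0\le1$. Apply Lemma \ref{le:compose} to these two functions and to $X^k_\tau$, and call the result $Z^k_\tau$. It has weight $CMw/R$. By Proposition \ref{pr:flow}(2) and \eqref{eq:Xerr},
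\begin{equation}\label{eq:terminal}
\|Z^k_\tau-Z_\tau\|\le C\delta_0\omega(x)+C\|X^k_\tau-X_\tau\|\le C\big(2^{-k_0/8}+\sqrt\tau\big)b_0.
\end{equation}
Set $Z^k_0=\E Z^k_\tau-\mathsf z_{[0,\tau]}$. For each dyadic interval $I$, again from coarse to fine, set
\[
Z^k_u=\E_uZ^k_t-\mathsf z_{I^+}.
\]
Let $G=Z^k-Z$. Then $\E_u\Delta_{I^+}G=\mathsf z_{I^+}-\E_u\Delta_{I^+}Z$ and $\E_s\Delta_{I^-}G=\E_s\Delta_IG-\E_s\Delta_{I^+}G$. So $\langle G\rangle_0=\beta_0$ and $\langle G\rangle_m\le\langle G\rangle_{m-1}+2\beta_m$, whence $\langle G\rangle_m\le C\sqrt\tau\,b_m$. Combining this with \eqref{eq:doob}, \eqref{eq:Xerr} and \eqref{eq:terminal}, we get
\[
e(k,m)\le C\big(2^{-k_0/8}+\sqrt\tau\big)b_m.
\]
Choose $k_0$ large and $\tau$ small, depending only on $\kappa$, so that \eqref{eq:indE} follows.

\smallskip\noindent\textbf{Conclusion of the proof.} At the two points of $\mathcal T_0$, the process $\xi^k$ has weight $CMw/R$. Suppose it has weight $M^{m-1}w$ on $\mathcal T_{m-1}$. By \eqref{eq:incweight} and the two midpoint formulas, its weight at the new points of $\mathcal T_m$ is
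\[
CM^{m-1}w+CM^{m+1}w/R.
\]
Take $M=2C$ and $R=\max(16,2C)M$, where $C\ge1$ exceeds the constants in these bounds. Then \eqref{eq:indW} follows by induction on $m$. The case $m=0$ of \eqref{eq:indE} and \eqref{eq:indW} is the proposition. \qed

\section{Sampling from optimal couplings}\label{se:sampling}

This section proves Theorem \ref{th:sampling}. We need an approximate sample from the first marginal. Under Assumption \ref{as}, the unadjusted Langevin algorithm started at $0$, with step size $c\eta^2$, is within $\eta\sqrt d$ of $\mu$ in $\W_2$ after $C\eta^{-2}\log(1/\eta)$ iterations \cite{DurmusMoulines}. Let $\widehat X$ be its output, coupled with $X\sim\mu$ so that $\|\widehat X-X\|\le\eta\sqrt d$. It suffices to obtain errors $C\eta\sqrt d$, since we may then decrease $\eta$.

\subsection{The unregularized problem}

Let $\widehat Y$ be the vector returned by Theorem \ref{th:main} on the input $\widehat X$. Then
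\[
\|\widehat Y-T(X)\|\le\eta\|\omega(\widehat X)\|+\kappa\|\widehat X-X\|\le C\eta\sqrt d.
\]
This proves (1) for $\epsilon=0$. For (2), take $n=\lceil\eta^{-4}\rceil$ independent copies and set $\widehat W^2=n^{-1}\sum_j|\widehat X_j-\widehat Y_j|^2$. Define $W_n$ in the same way from the pairs $(X_j,T(X_j))$. The triangle inequality gives $\E|\widehat W-W_n|\le C\eta\sqrt d$. The fourth moments of $\mu$ and $\nu$ are at most $Cd^2$, so
\[
\E|W_n-\W_2(\mu,\nu)|^2\le\E|W_n^2-\W_2^2(\mu,\nu)|\le Cd/\sqrt n\le C\eta^2d.
\]

\subsection{The entropic problem}\label{se:entropic}

Fix $\epsilon>0$; constants may now depend on it. The optimal coupling has the form \cite{Nutz}
\[
\pi_\epsilon(dx,dy)=e^{(x\cdot y-\varphi(x)-\psi(y))/\epsilon}\mu(dx)\nu(dy),\qquad\varphi(x)=\epsilon\log\int e^{(x\cdot y-\psi(y))/\epsilon}\nu(dy),
\]
with the symmetric formula for $\psi$. Both potentials are convex and finite almost everywhere, hence everywhere, and so they are smooth. The gradient $\nabla\varphi(x)$ is the conditional mean of $y$ given $x$, and $\epsilon\nabla^2\varphi(x)$ is the conditional covariance. The Brascamp--Lieb inequality gives $0\preceq\nabla^2\varphi\preceq(\kappa/\epsilon)\Id$. The same holds for $\psi$.

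Consider the Gibbs sampler $Z_0=x,Z_1,Z_2,\ldots$ of $\pi_\epsilon$, which draws $y$ given $x$ at odd times and $x$ given $y$ at even times. We derive a closed equation for it in which the potentials do not appear. Let $(W_k,\varphi_k)$ be $(V,\psi)$ for odd $k$ and $(U,\varphi)$ for even $k$. Let $r\in(0,1)$ solve $1-r^2=\epsilon\kappa r$, and set
\[
p=1-r^2,\qquad F_k(z)=z-\kappa^{-1}\nabla W_k(z),\qquad\mathcal R_k=\int_{k-1}^k\E_t\,dt.
\]
Each $F_k$ is $(1-\kappa^{-2})$-Lipschitz. For $\theta\in(r^2,1)$, let $\HH$ be the space of adapted sequences $(\xi_k)_{k\ge1}$ with $\|\xi\|_\HH^2=\sum_k\theta^k\|\xi_k\|^2<\infty$. Define $\K\xi=z$ by
\begin{equation}\label{eq:Kdef}
q_k=\sum_{l\ge k}(-r)^{l-k}\E_k\xi_l,\qquad z_k=rz_{k-1}+p\,\mathcal R_kq_k,\qquad z_0=0.
\end{equation}
This operator is bounded on $\HH$ because $r<\sqrt\theta$. Finally, let $G_0=x$ and $G_k=rG_{k-1}+\sqrt{\epsilon r}(B_k-B_{k-1})$, and define $\Psi^x(\xi)=G+\K\big((F_k(\xi_k))_k\big)$.

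\begin{lemma}\label{le:contraction}
If $\theta$ is close enough to $1$, then $\Psi^x$ is a contraction on $\HH$, with a constant that depends only on $(\kappa,\epsilon)$.
\end{lemma}

\begin{proof}
In \eqref{eq:Kdef} we have $\xi_k=q_k+r\E_kq_{k+1}$ and $p\,\E_kq_{k+1}=\E_kz_{k+1}-rz_k$. Hence
\[
\xi_k=z_k+(1-\mathcal R_k)q_k+\frac rp\big(\E_kz_{k+1}-z_{k-1}\big).
\]
The operator $\mathcal R_k$ is self-adjoint on $L^2$, lies between $0$ and $1$, and fixes $z_{k-1}$. Therefore
\[
\E[z_k\cdot(1-\mathcal R_k)q_k]=p\,\E[\mathcal R_kq_k\cdot(1-\mathcal R_k)q_k]\ge0.
\]
Take the inner product of $\xi$ and $z$ in $\HH$ and sum by parts:
\[
\|\xi\|_\HH\|z\|_\HH\ge\|z\|_\HH^2+\frac rp(1-\theta)\sum_{k\ge1}\theta^k\E[z_k\cdot z_{k+1}]\ge\Big(1-\frac{r(1-\theta)}{p\sqrt\theta}\Big)\|z\|_\HH^2.
\]
So the norm of $\K$ is at most $1+\kappa^{-2}$ for $\theta$ near $1$, and $\Psi^x$ is then $(1-\kappa^{-4})$-Lipschitz.
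\end{proof}

\begin{lemma}\label{le:gibbs}
For $\mu$-almost every $x$, the fixed point $Z^x$ of $\Psi^x$ has the law of the Gibbs sampler started at $x$.
\end{lemma}

\begin{proof}
We use F\"ollmer's construction \cite{Follmer,Lehec}. Let $s>0$, and let $g$ be a function with bounded Hessian and $\nabla^2g\succeq a\Id$, where $a>0$. Then there is an $\F_1$-measurable $Z$, with density proportional to $e^{-g}$, such that
\begin{equation}\label{eq:follmer}
Z=\sqrt s\,B_1+\int_0^1\E_t[Z-s\nabla g(Z)]\,dt.
\end{equation}
Indeed, take the Doob transform of $\sqrt sB$ with this terminal law. Given its position $z$ at time $t$, the endpoint has density proportional to
\[
\exp\Big(-g(y)+\frac{|y|^2}{2s}-\frac{|y-z|^2}{2s(1-t)}\Big),
\]
and the drift is the mean of $y-s\nabla g(y)$ under this density. By the Poincar\'e inequality, the drift is Lipschitz in $z$ with constant $\sup\|\Id-s\nabla^2g\|_\op/(as(1-t)+t)$. So the process is a strong solution of its equation, which gives \eqref{eq:follmer}. The solution depends measurably on a linear term added to $g$.

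Given $Z_{k-1}$, the density of $Z_k$ is proportional to $e^{-g_k}$, where $g_k(z)=W_k(z)+(\varphi_k(z)-z\cdot Z_{k-1})/\epsilon$. Construct $Z_k$ by \eqref{eq:follmer} on $[k-1,k]$, with $s=\epsilon r$. By stationarity, $Z\in\HH$ for $\mu$-almost every $x$. Since $\nabla\varphi_k(Z_k)=\E_kZ_{k+1}$ and $\epsilon r\nabla W_k(z)=p(z-F_k(z))$, equation \eqref{eq:follmer} reads
\[
Z_k=rZ_{k-1}+\sqrt{\epsilon r}(B_k-B_{k-1})+p\,\mathcal R_kq_k,\qquad q_k:=F_k(Z_k)-\frac rp\big(\E_kZ_{k+1}-rZ_k\big).
\]
The first identity at index $k+1$ gives $\E_kZ_{k+1}-rZ_k=p\,\E_kq_{k+1}$. Thus $q_k=F_k(Z_k)-r\E_kq_{k+1}$. Iterate this relation; the remainder tends to zero because $q\in\HH$ and $r<\sqrt\theta$. We obtain $Z=\Psi^x(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sampling}(1) for $\epsilon>0$]
Let $Z^{(n)}$ be the $n$th iterate of $\Psi^x$ started from $0$. Since $\|\Psi^x(0)\|_\HH\le C\omega(x)$, Lemma \ref{le:contraction} gives
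\[
\|Z^{(n)}_1-Z^x_1\|\le Ce^{-cn}\omega(x),\qquad\|Z^x_1-Z^{x'}_1\|\le C|x-x'|.
\]
Let $j,l$ be independent, each equal to $m\ge0$ with probability $(1-r)r^m$, and let $u$ be an independent uniform variable in $[0,1]$. Then $(\K\xi)_k$ is $p(1-r)^{-2}$ times the mean over $(j,l,u)$ of
\[
(-1)^l\,1_{\{j<k\}}\,\E_{k-j-u}\,\xi_{k-j+l}.
\]
Similarly, $G_k-r^kx$ is a constant times the mean over $j$ of $1_{\{j<k\}}(B_{k-j}-B_{k-j-1})$. By Lemma \ref{le:rules} and induction, $Z_k^{(n)}$ has weight $C^n$, uniformly in $k$.

Take $n=\lceil C\log(1/\eta)\rceil$. Let $\widehat Y$ be the estimator of $Z_1^{(n)}$ with accuracy $\eta$, run on the input $\widehat X$ and an independent Brownian motion. It takes at most $\eta^{-C}$ steps, and $\|\widehat Y-Z_1^X\|\le C\eta\sqrt d$. By Lemma \ref{le:gibbs}, $(X,Z_1^X)$ has law $\pi_\epsilon$.
\end{proof}

\appendix

\section{The parabolic equation and the reduction to regular pairs}\label{ap}

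\subsection{Existence and Hessian bounds}

Let $(U,V)$ be regular, and write $U=|\cdot|^2/2+U_0$ and $V=|\cdot|^2/2+V_0$. The substitution $\Phi_t(x)=|x|^2/2+v(t,e^{-t}x)$ turns \eqref{eq:PMA} into
\[
\partial_tv=\log\det(\Id+e^{-2t}\nabla^2v)-\tfrac12e^{-2t}|\nabla v|^2-V_0(e^tz+e^{-t}\nabla v)+U_0(e^tz),\qquad v(0,\cdot)=0.
\]
On bounded time intervals the data are bounded, together with all their derivatives. The local theory of fully nonlinear parabolic equations in H\"older spaces \cite[Chapter 8]{Lunardi} and Schauder estimates give a smooth solution for a short time. Its derivatives of all orders are bounded, and $\nabla^2\Phi$ is uniformly positive.

Let $S$ be a time up to which such a solution exists, and apply Lemma \ref{le:ito}. We have $Q\succeq0$, and
\[
f\succeq\kappa^{-1}A^2-\kappa\Id,\qquad-A^{-1}fA^{-1}\succeq\kappa^{-1}A^{-2}-\kappa\Id.
\]
Fix a unit vector $e$. By Jensen's inequality, both $a(t)=\E[e\cdot A_te]$ and $a(t)=\E[e\cdot A_t^{-1}e]$ satisfy $a'\ge\kappa^{-1}a^2-\kappa$ and $a(S)=1$. If $a(0)>\kappa$, then $a$ would be increasing, which is impossible. This proves Proposition \ref{pr:flow}(1) up to time $S$.

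The maximum principle gives $|v|\le t(\sup|U_0|+\sup|V_0|)$. So on bounded time intervals $v$ and $\nabla^2v$ are bounded, and hence so are $\nabla v$ and $\partial_tv$. By interpolation, $\nabla v$ is uniformly H\"older continuous in space and time. The equation is thus uniformly parabolic and concave in the Hessian, with H\"older continuous lower-order terms. The Evans--Krylov and Schauder estimates \cite[Chapters IV and XI--XIV]{Lieberman} then bound $v$ in parabolic $C^{2,\beta}$ for some $\beta>0$. The solution therefore extends to all times.

\subsection{Approximation}

Let $(U,V)$ satisfy Assumption \ref{as}. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and let $\chi_n(x)=\chi(\log|x|/\log n)$. Let $u_n$ be a mollification of $U-|\cdot|^2/2$ at scale $1/n$. Set $U_n=|\cdot|^2/2+\chi_nu_n$, plus a normalizing constant, and define $V_n$ likewise.

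With $d$ fixed, the $j$th derivatives of $\chi_n$ are $O(|x|^{-j}/\log n)$ for $1\le j\le3$, and they vanish for $|x|\le n$. The $j$th derivatives of $u_n$ are $O((1+|x|)^{2-j})$ for $j\le2$. Hence every term of $\nabla^2U_n$ or $\nabla^3U_n$ that contains a derivative of $\chi_n$ tends to zero uniformly. For large $n$, the pair $(U_n,V_n)$ is therefore regular with parameter $2\kappa$. It converges to $(U,V)$ locally in $C^2$.

By Proposition \ref{pr:flow}(2), the corresponding maps $(T_n,\nabla T_n)$ are $C$-Lipschitz and bounded by $C\omega$. Any locally uniform limit of $T_n$ is the gradient of a convex function and pushes $\mu$ to $\nu$, so it equals $T$. Thus $(T_n,\nabla T_n)\to(T,\nabla T)$ locally uniformly, which proves Theorem \ref{th:calabi} in general.

Finally, run the algorithm of Section \ref{se:scheme} with parameter $2\kappa$. For fixed random choices, its output is a finite composition of continuous maps and of first and second derivatives of the potentials. The output for $(U_n,V_n)$ therefore converges almost surely to the output for $(U,V)$. Fatou's lemma gives Theorem \ref{th:main} in general.

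\begin{thebibliography}{99}

\bibitem{AY} H.~Araki and S.~Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.

\bibitem{BEMN} S.~Beigi, O.~Etesami, M.~Mahmoody, and A.~Najafi, \emph{New algorithmic directions in optimal transport and applications for product spaces}, ISAAC 2025, arXiv:2509.21502.

\bibitem{Berman} R.J. Berman, \emph{The Sinkhorn algorithm, parabolic optimal transport and geometric Monge--Amp\`ere equations}, Numer. Math. \textbf{145} (2020), 771--836.

\bibitem{Bhatia} R.~Bhatia, \emph{Positive definite matrices}, Princeton University Press, 2007.

\bibitem{Brenier} Y.~Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{Caffarelli} L.A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

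\bibitem{Calabi} E.~Calabi, \emph{Improper affine hyperspheres of convex type and a generalization of a theorem by K.~J\"orgens}, Michigan Math. J. \textbf{5} (1958), 105--126.

\bibitem{CKP} B.~Capdeville, Y.-H. Kim, and S.~Pal, \emph{Mirror Langevin diffusions: Convergence rates and Markov chain approximations}, arXiv:2607.22892 (2026).

\bibitem{ChaintronLacker} L.-P. Chaintron and D.~Lacker, \emph{Geodesic convexity and strengthened functional inequalities in submanifolds of Wasserstein space}, arXiv:2508.13698 (2025).

\bibitem{ChenGatmiry} Y.~Chen and K.~Gatmiry, \emph{When does Metropolized Hamiltonian Monte Carlo provably outperform Metropolis-adjusted Langevin algorithm?}, arXiv:2304.04724 (2023).

\bibitem{CLP} G.~Conforti, D.~Lacker, and S.~Pal, \emph{Projected Langevin dynamics and a gradient flow for entropic optimal transport}, arXiv:2309.08598 (2023).

\bibitem{CEF} D.~Cordero-Erausquin and A.~Figalli, \emph{Regularity of monotone transport maps between unbounded domains}, Discrete Contin. Dyn. Syst. \textbf{39} (2019), 7101--7112.

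\bibitem{Darling} R.W.R. Darling, \emph{Constructing gamma-martingales with prescribed limit, using backwards SDE}, Ann. Probab. \textbf{23} (1995), 1234--1261.

\bibitem{DKPS} N.~Deb, Y.-H. Kim, S.~Pal, and G.~Schiebinger, \emph{Wasserstein mirror gradient flow as the limit of the Sinkhorn algorithm}, arXiv:2307.16421 (2023).

\bibitem{Delarue} F.~Delarue, \emph{On the existence and uniqueness of solutions to FBSDEs in a non-degenerate case}, Stochastic Process. Appl. \textbf{99} (2002), 209--286.

\bibitem{DurmusMoulines} A.~Durmus and \'E.~Moulines, \emph{High-dimensional Bayesian inference via the unadjusted Langevin algorithm}, Bernoulli \textbf{25} (2019), 2854--2882.

\bibitem{EHJK} W.~E, M.~Hutzenthaler, A.~Jentzen, and T.~Kruse, \emph{On multilevel Picard numerical approximations for high-dimensional nonlinear parabolic partial differential equations and high-dimensional nonlinear backward stochastic differential equations}, J. Sci. Comput. \textbf{79} (2019), 1534--1571.

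\bibitem{FSZ} Q.~Feng, N.~Sauldubois, and X.~Zhang, \emph{Initialization stability and convergence of projected Langevin dynamics}, arXiv:2610.35369 (2026).

\bibitem{Follmer} H.~F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes}, Stochastic Differential Systems, Springer, 1985, pp.~156--163.

\bibitem{Giles} M.B. Giles, \emph{Multilevel Monte Carlo path simulation}, Oper. Res. \textbf{56} (2008), 607--617.

\bibitem{Gubinelli} M.~Gubinelli, \emph{Controlling rough paths}, J. Funct. Anal. \textbf{216} (2004), 86--140.

\bibitem{Heinrich} S.~Heinrich, \emph{Monte Carlo complexity of global solution of integral equations}, J. Complexity \textbf{14} (1998), 151--175.

\bibitem{HutterRigollet} J.-C. H\"utter and P.~Rigollet, \emph{Minimax estimation of smooth optimal transport maps}, Ann. Statist. \textbf{49} (2021), 1166--1194.

\bibitem{HN} M.~Hutzenthaler and T.A. Nguyen, \emph{Full history recursive multilevel Picard approximations suffer from the curse of dimensionality for the Hamilton--Jacobi--Bellman equation of a stochastic control problem}, arXiv:2506.23969 (2025).

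\bibitem{Kendall} W.S. Kendall, \emph{Probability, convexity, and harmonic maps with small image I: Uniqueness and fine existence}, Proc. London Math. Soc. \textbf{61} (1990), 371--406.

\bibitem{KMW} Y.-H. Kim, R.J. McCann, and M.~Warren, \emph{Pseudo-Riemannian geometry calibrates optimal transportation}, Math. Res. Lett. \textbf{17} (2010), 1183--1197.

\bibitem{KK} B.~Klartag and A.V. Kolesnikov, \emph{Eigenvalue distribution of optimal transportation}, Anal. PDE \textbf{8} (2015), 33--55.

\bibitem{Kolesnikov} A.V. Kolesnikov, \emph{Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures}, Discrete Contin. Dyn. Syst. \textbf{34} (2014), 1511--1532.

\bibitem{Le} K.~L\^e, \emph{A stochastic sewing lemma and applications}, Electron. J. Probab. \textbf{25} (2020), paper no.~38.

\bibitem{Lehec} J.~Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{49} (2013), 885--899.

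\bibitem{Lieberman} G.M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem{Lunardi} A.~Lunardi, \emph{Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, 1995.

\bibitem{Nutz} M.~Nutz, \emph{Introduction to entropic optimal transport}, lecture notes, 2021.

\bibitem{PengWu} S.~Peng and Z.~Wu, \emph{Fully coupled forward-backward stochastic differential equations and applications to optimal control}, SIAM J. Control Optim. \textbf{37} (1999), 825--843.

\bibitem{RuhVilms} E.A. Ruh and J.~Vilms, \emph{The tension field of the Gauss map}, Trans. Amer. Math. Soc. \textbf{149} (1970), 569--573.

\end{thebibliography}

\end{document}
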